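\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\dv}{div}

\title[Almost every Sobolev vector field]{Almost every Sobolev vector field has \\ non-unique solutions to the continuity equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that almost every incompressible $W^{1,p}$ vector field ($p<d$), in the sense of prevalence, joins almost every pair of points by a trajectory and every pair of bounded probability densities by a solution of the continuity equation. Uniqueness of $L^r$ densities fails for almost every such field whenever it fails for one.
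\end{abstract}

\maketitle

\section{Introduction}

We study the continuity equation
\begin{equation}\label{eq:CE}
\partial_t\rho+\dv(\rho b)=0,\qquad \dv b=0
\end{equation}
on $[0,1]\times\T^d$, where $\T^d=\R^d/\mathbb Z^d$ and $d\ge2$, together with the equation of its trajectories,
\begin{equation}\label{eq:ODE}
\gamma'(t)=b(t,\gamma(t)).
\end{equation}
Throughout, $1\le p<d$ is fixed and $X$ is the Banach space of divergence-free fields in
\[
\text{(C)}\quad C\big([0,1];W^{1,p}(\T^d)\big)\qquad\text{or in}\qquad\text{(L)}\quad L^1\big(0,1;W^{1,p}(\T^d)\big).
\]
Let $p^*=dp/(d-p)$, and define $r_*\in(1,\infty]$ by
\[
\frac1p+\frac{d-1}{d\,r_*}=1 .
\]
Our main result is the following.

\begin{theorem}[Non-uniqueness for almost every Sobolev field]\label{thm:ae}
Almost every $b\in X$ has the following properties, for all $0\le t_0<t_1\le1$.
\begin{enumerate}[(a)]
\item For almost every $(x,y)\in\T^d\times\T^d$ there is a trajectory of $b$ with $\gamma(t_0)=x$ and $\gamma(t_1)=y$.
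\item For any two bounded probability densities $\rho_0,\rho_1$ there is a nonnegative weak solution $\rho\in L^\infty(t_0,t_1;L^1)$ of \eqref{eq:CE} with $\rho(t_0)=\rho_0$ and $\rho(t_1)=\rho_1$.
\item For any such $\rho_0,\rho_1$, any $1\le r<r_*$ and any $\e>0$ there is a nonnegative weak solution $\rho\in L^\infty(t_0,t_1;L^r)$ with $\rho(t_0)=\rho_0$ and $\|\rho(t_1)-\rho_1\|_{L^r}\le\e$.
\end{enumerate}
\end{theorem}

A \emph{trajectory} is an absolutely continuous solution of \eqref{eq:ODE}, for an arbitrary fixed Borel representative of $b$. A \emph{weak solution} is a distributional solution with $\rho b\in L^1$ which is weakly-$*$ continuous in time as a measure.

\emph{Almost every} is meant in the sense of Christensen \cite{Chr} and of Hunt, Sauer and Yorke \cite{HSY}. The property has to hold on a Borel set $P\subset X$ for which there is a compactly supported probability measure $\mu$ on $X$ with
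\[
\mu\{w: u+w\in P\}=1\qquad\text{for every }u\in X .
\]
Such sets are called \emph{prevalent}. In finite dimension they are the sets of full Lebesgue measure. In general they are dense, and translates and countable intersections of prevalent sets are prevalent.

\bigskip

Let us recall what is known. DiPerna and Lions \cite{DL} proved that every $b\in X$ has a unique measure-preserving flow, and that weak solutions in $L^\infty_tL^r_x$ are unique if $1/p+1/r\le1$. Ambrosio \cite{Amb} extended the theory of bounded solutions to $BV$ fields.

Modena and Sz\'ekelyhidi \cite{MS1} discovered that uniqueness can fail for less integrable densities. In \cite{MS2} they obtained counterexamples with a continuous field, for $r=1$ and $p<d-1$. Their convex integration method was developed further in \cite{MSa,BCD,CL,CCK}. It was shown in \cite{BCD,PS,Kum} that trajectories can be non-unique for a set of starting points of positive, and even full, measure when $p<d$. This is impossible when $p>d$, by a result of Caravenna and Crippa \cite{CC}.

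The range of exponents is now settled. For every $r<r_*$, Bru\`e, Colombo and Kumar \cite{BCK} constructed a field with two nonnegative solutions in $C_tL^r_x$ having the same initial datum. For $r\ge r_*$, uniqueness in $L^\infty_tL^r_x$ holds for every $b\in X$. This was proved by Colombo and Sorella \cite{CS} and by Huysmans \cite{Huy}, after the result of Bru\`e, Colombo and De Lellis \cite{BCD} on nonnegative solutions.

In all these counterexamples the field and the density are built together and are tuned to each other at every scale. This leaves open whether non-uniqueness is the exception or the rule among Sobolev fields. The question of how many fields have unique solutions has been studied in terms of Baire category by Lions \cite{Lio}, by Bernard \cite{Ber}, and recently by Cianfrocca and Modena \cite{CM}. In that sense uniqueness is generic, although the Sobolev counterexamples are dense \cite{CM}. For particular classes of random fields with less than one derivative, almost sure results on uniqueness and non-uniqueness can be found in \cite{BBDM,CHR}.

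Theorem \ref{thm:ae} shows that in the sense of measure non-uniqueness is the rule. Combined with \cite{CS,Huy}, it gives a dichotomy with no intermediate case:
\begin{center}
\emph{if $r\ge r_*$, then uniqueness in $L^\infty_tL^r_x$ holds for every $b\in X$;\\
if $r<r_*$, then it fails for almost every $b\in X$.}
\end{center}

Moreover, the failure is as large as it can be. In \cite{MS2} one first chooses a zero-mean target $\bar\rho$, and then constructs a field for which some solution goes from $0$ to $\bar\rho$. By (b), after subtracting a constant solution, a typical field does this for all bounded $\bar\rho$ at once, and on every time interval. By (a), the ODE of a typical field allows almost any final position from almost any initial one, although the DiPerna--Lions flow is unique and stable.

We also point out what is not proved here. Our fields are unbounded, as (a) forces them to be, and we do not know whether non-uniqueness is prevalent among continuous Sobolev fields. Our densities are only shown to be weakly continuous in time. The case $p=d$ is not treated.

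\bigskip

Theorem \ref{thm:ae} follows from a statement about random perturbations of an arbitrary field, which need not have any derivative. Let $Y$ be the space of divergence-free fields in $L^1(0,1;L^{p^*})$, so that $X\subset Y$. We call an exponent $r$ \emph{admissible} if $1<r<r_*$ and its conjugate satisfies $r'\le p^*$. Since $(r_*)'=(d-1)p/(d-p)<p^*$, all exponents slightly below $r_*$ are admissible (all large ones if $p=1$).

Let $b\in Y$ and $J=[t_0,t_1]$. A \emph{generalized flow} of $b$ on $J$ is a probability measure $\eta$ on $C(J;\T^d)$ which is concentrated on trajectories of $b$, and under which $\gamma(t)$ has a density $\rho_t$ for every $t$ (compare \cite{Bre,Amb}). This notion does not depend on the representative of $b$. The law of $(\gamma(t_0),\gamma(t_1))$ is called the \emph{endpoint law}.

\begin{definition}
We write $b\in\F(J,r,\e,K,L)$ if $b\in Y$ has a generalized flow on $J$ such that
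\begin{itemize}
\item its endpoint law is at most $(1+\e)\,\Leb^d\otimes\Leb^d$;
\item $\|\rho_t\|_{L^r}\le K$ for all $t\in J$;
\item the mean length of its curves is at most $L$.
\end{itemize}
We call $b$ \emph{scrambling} if for every $J\subset[0,1]$ and every admissible $r$ there is $L$ with the following property: for every $\e>0$ there is $K$ such that $b\in\F(J,r,\e,K,L)$.
\end{definition}

Set $q=p^*$ in case (C) and $q=1$ in case (L), and write $\|u\|:=\|u\|_{L^q(0,1;L^{p^*})}$. By the Sobolev embedding, $\|u\|\le C\|u\|_X$.

\begin{theorem}\label{thm:main}
For every $\e>0$ there is a compactly supported probability measure $\mu$ on $\{w\in X:\|w\|_X\le\e\}$, invariant under spatial translations, with the following property. For every divergence-free $u$ with $\|u\|<\infty$, the field $u+w$ is scrambling for $\mu$-almost every $w$.
\end{theorem}

In particular, Theorem \ref{thm:ae} holds in every Banach space of divergence-free fields that lies between $X$ and $L^q_tL^{p^*}_x$, with continuous embeddings. Examples are the divergence-free fields in $L^\infty_tW^{1,p}_x$ and, for $p=1$, in $L^1_tBV_x$.

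\begin{proof}[Proof of Theorem \ref{thm:ae} assuming Theorem \ref{thm:main}]
The scrambling fields form a Borel set by Lemma \ref{l:F} below, and this set is prevalent by Theorem \ref{thm:main}. It remains to check (a)--(c) for a scrambling field $b$.

We will use the following fact. If $\eta$ is a generalized flow with finite mean length and $f\ge0$ is a bounded Borel function of the curve, then the time marginals of $f\eta$ form a nonnegative weak solution. This follows from the chain rule along each curve.

Fix an admissible $r$. Let $\eta_n$ be generalized flows on $[t_0,t_1]$ as in the definition, with $\e=2^{-n}$ and a common $L$. Let $k_n\le1+2^{-n}$ be the density of the endpoint law of $\eta_n$, and let $P_n=\{k_n\ge1/2\}$. Since $\int k_n=1$, the complement of $P_n$ has measure at most $2^{1-n}$. Hence almost every pair $(x,y)$ lies in $P_n$ for all large $n$.

Let $\eta_n^{x,y}$ be the measure $\eta_n$ conditioned on the endpoints $x,y$. Let $\lambda_n(x,y)$ be its mean length on $P_n$, and $0$ elsewhere. Then $\int\lambda_n\le2L$, so $\lambda=\liminf\lambda_n$ is integrable by Fatou's lemma. Let $n(x,y)$ be the first $n$ with $(x,y)\in P_n$ and $\lambda_n(x,y)\le\lambda(x,y)+1$, and put
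\[
\eta=\iint\eta^{x,y}_{n(x,y)}\,dx\,dy .
\]
Since $\eta\le2\sum_n\eta_n$, this is a generalized flow. Its mean length is at most $2L+1$ and its endpoint law is exactly $\Leb^d\otimes\Leb^d$. This proves (a). The weight $f=\rho_0(\gamma(t_0))\rho_1(\gamma(t_1))$ gives (b).

For (c) we may assume that $r$ is admissible. Let $\rho_0,\rho_1\le m$, and weight $\eta_n$ by the bounded function $\rho_0(x)\rho_1(y)\mathbf 1_{P_n}(x,y)/k_n(x,y)$ of the endpoints. We obtain a solution in $L^\infty_tL^r_x$ with mass at least $1-2^{1-n}m^2$, which is at most $\rho_0$ at time $t_0$ and at most $\rho_1$ at time $t_1$.

Transport the missing part of $\rho_0$ by a generalized flow with $\rho_t\equiv1$, which exists by Lemma \ref{l:F}. This part stays between $0$ and $m$. The sum $\rho$ of the two solutions satisfies
\[
\rho(t_0)=\rho_0,\qquad |\rho(t_1)-\rho_1|\le m,\qquad \|\rho(t_1)-\rho_1\|_{L^1}\le2^{2-n}m^2 .
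\]
Taking $n$ large proves (c).
\end{proof}

\section{Comments on the proof}

This section explains the construction informally. It is not used in the proofs.

\subsection{The threshold}
A field bounded in $W^{1,p}$ can translate a cube of side $\delta$ rigidly with speed $\delta^{1-d/p}$. We call such a moving cube a \emph{shuttle}. If the density has unit $L^r$ norm, a shuttle can hold a mass $m=\delta^{d/r'}$. Carrying the mass $m$ over a distance $\ell$ therefore takes the time
\[
\ell\,m^{\omega},\qquad \omega=r'\Big(\frac1p-\frac1d\Big).
\]
Suppose that a uniform density is collected scale by scale. At scale $\ell$ there are $\ell^{-d}$ parcels of mass $\ell^d$, and moving them one after another takes the time $\ell^{1-d+d\omega}$. This is summable over dyadic scales exactly when $\omega>1-1/d$, that is, when $r<r_*$. The same inequality is the condition for irrigating Lebesgue measure at finite cost in branched transport \cite{Xia,MSM}.

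Travelling blobs were used in \cite{MSa,BCD,Kum}. The idea of loading them, one after another, by smaller copies of the whole construction is due to Bru\`e, Colombo and Kumar \cite{BCK}. In those works the density sits exactly where the field expects it. For us the field is $u+w$, and $w$ has to be chosen without knowing $u$. This raises three issues.

\subsection{First issue: drift}
The background $u$ pushes the cargo out of the shuttle. Shuttles are fast, so the drift is small over a trip of bounded length in units of $\delta$. The trips that are needed are much longer than this. We cut them into short hops, and after each hop we gather the cargo again by a smaller copy of the construction.

\subsection{Second issue: losses}
Every hop and every gathering loses a small fraction of the mass. There are so many of them that these losses would add up to everything.

To avoid this we ask more of the basic operation, which we call a \emph{mixer}. It must join almost every starting point in a large subset of its cube to almost every final point in another large subset, and the two points must be independent. When mixers are chained, we can then choose the intermediate points among those which are not lost. This multiplies the density in each mixer by a dimensional constant. Because of independence, these constants are not multiplied along the chain. We pay only once per generation, and a large scale ratio $\Lambda$ absorbs this cost.

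Independence requires that every subcube be connected to every other one. Direct connections would be too slow to reach $r_*$. We use instead the bit-fixing routes of the hypercube, familiar from parallel computation \cite{Val}, which cost only a factor $\log\Lambda$.

\subsection{Third issue: large values of the background}
Since $u$ is unbounded, it can be faster than a given shuttle. We translate $w$ at random. In case (C), a shuttle of size $\delta$ is then disturbed with probability about $\delta^d$, by the Sobolev embedding. These probabilities are summable over all shuttles of all generations. With high probability, therefore, none of them is disturbed.

\section{Technical tools}

We write $|E|$ for Lebesgue measure and set
\[
\bar\beta:=\frac dp-1\in(0,d-1].
\]
Note that $\bar\beta p^*=d$, and that $r<r_*$ is equivalent to $r'\bar\beta>d-1$. Cubes are closed and parallel to the axes. Increments and lengths of curves on $\T^d$ are those of their lifts to $\R^d$. The letter $C$ denotes constants which depend only on $d$ and $p$.

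We use the following result of \cite{DL}. A divergence-free $b\in L^1(0,1;W^{1,1})$ has a flow $\Phi(t,s,x)$. For every $s$ and almost every $x$, the curve $t\mapsto\Phi(t,s,x)$ is a trajectory passing through $x$ at time $s$. For all $s,t$, the map $\Phi(t,s,\cdot)$ preserves Lebesgue measure and is invertible up to null sets.

\subsection{Generalized flows}
The first lemma is the compactness argument behind the superposition principle of \cite{Amb}.

\begin{lemma}\label{l:compact}
Let $1<r<\infty$ and $b_n\to b$ in $L^1(J;L^{r'})$. Let $\eta_n$ be probability measures on absolutely continuous curves $J\to\T^d$. Assume that all their time marginals have densities with $L^r$ norm at most $K$, and that
\[
\int\!\!\int_J|\gamma'-b_n(t,\gamma)|\,dt\,d\eta_n\to0 .
\]
Then a subsequence converges narrowly to a generalized flow of $b$ with $\|\rho_t\|_{L^r}\le K$. Common upper bounds on the endpoint laws and on the mean lengths pass to the limit.
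\end{lemma}

\begin{proof}
Let $\bar b$ be a continuous field and $e=\|b-\bar b\|_{L^1(J;L^{r'})}$. By H\"older's inequality,
\[
\limsup_n\int\!\!\int_J|\gamma'-\bar b(t,\gamma)|\,dt\,d\eta_n\le Ke .
\]
The oscillation of $\gamma$ on any interval of length $\tau$ is at most $\tau\|\bar b\|_\infty+\int_J|\gamma'-\bar b(t,\gamma)|\,dt$. Since $e$ can be made arbitrarily small, the sequence is tight. Let $\eta$ be a limit point. The bounds on the marginals, on the endpoint law and on the length pass to $\eta$ by lower semicontinuity.

With $t_0=\min J$, the function
\[
\Psi_{\bar b}(\gamma)=\min\Big\{1,\ \max_{t\in J}\Big|\gamma(t)-\gamma(t_0)-\int_{t_0}^t\bar b(s,\gamma(s))\,ds\Big|\Big\}
\]
is continuous, so $\int\Psi_{\bar b}\,d\eta\le Ke$. Hence $\int\Psi_b\,d\eta\le2Ke$. Letting $e\to0$ shows that $\eta$ is concentrated on trajectories of $b$.
\end{proof}

\begin{lemma}\label{l:F}
Let $r$ be admissible.
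\begin{enumerate}[(a)]
\item Each set $\F(J,r,\e,K,L)$ is closed in $Y$.
\item Each $b\in Y$ has a generalized flow on $[0,1]$ with $\rho_t\equiv1$.
\item If $I\subset J$, $\e\le1$, $K\ge2$ and $b\in\F(I,r,\e,K,L)$, then
\[
b\in\F\big(J,r,\e,K,L+2\|b\|_{L^1}\big).
\]
\item The scrambling fields form a Borel subset of $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Lemma \ref{l:compact}, since $r'\le p^*$. For (b), apply the same lemma to the flows of spatial mollifications of $b$, started from Lebesgue measure.

For (c), let $\theta$ be the generalized flow from (b). Its mean length is $\|b\|_{L^1}$. Given a random curve on $I$, attach to it a past and a future, drawn independently from $\theta$ conditioned on the respective endpoint. The endpoint law on $I$ is at most $(1+\e)\Leb^d\otimes\Leb^d$. Hence the joint law of the past and the future is at most $1+\e$ times the product of their laws under $\theta$. This gives all three bounds on $J$.

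By (c), in the definition of a scrambling field it is enough to use intervals with rational endpoints and a sequence of exponents $r$ increasing to $r_*$. We may also take $1/\e$, $K$ and $L$ to be integers. So (d) follows from (a).
\end{proof}

\begin{remark}
The sets $\F$ contain no smooth field, because the endpoint law of a smooth flow is concentrated on a graph. They are therefore nowhere dense in $X$. Thus the scrambling fields form a meagre set, in agreement with \cite{Lio,Ber,CM}.
\end{remark}

\subsection{Shuttles}

\begin{lemma}\label{l:shuttle}
Let $\beta>0$, $0<\delta\le1/4$ and $y_0\ne y_1$ in $\R^d$. On any time interval of length $|y_1-y_0|\delta^\beta$ there are a monotone parametrization $y(t)$ of the segment from $y_0$ to $y_1$ and a smooth divergence-free field $v$ with the following properties. The field vanishes near the ends of the time interval. It equals $y'(t)$ on the cube of side $\delta$ centred at $y(t)$, and it is supported in the concentric cube of side $2\delta$. Moreover,
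\begin{gather*}
\|v(t)\|_{W^{1,p}}\le C\delta^{\bar\beta-\beta},\\
\int\|v(t)\|_{W^{1,p}}\,dt\le C|y_1-y_0|\,\delta^{\bar\beta},\qquad
\iint|v|\,dx\,dt\le C|y_1-y_0|\,\delta^{d}.
\end{gather*}
\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty((-1,1)^d)$ equal to $1$ on a neighbourhood of $[-\frac12,\frac12]^d$. For each $j$ pick $k\ne j$ and set
\[
W_j=\partial_k(\chi x_k)\,e_j-\partial_j(\chi x_k)\,e_k .
\]
This field is divergence free and equals $e_j$ on $[-\frac12,\frac12]^d$. Choose $y$ smooth, constant near the ends of the interval, and with $|y'|\le2\delta^{-\beta}$. Put
\[
v(t,x)=\sum_jy_j'(t)\,W_j\Big(\frac{x-y(t)}\delta\Big).
\]
The estimates follow by scaling.
\end{proof}

We call $v$ a \emph{shuttle of size $\delta$ and length $|y_1-y_0|$}.

\section{Statement of the main proposition and proof of Theorem \ref{thm:main}}

For an interval $J$, let $J^-$ be its first half. For a field $w$ on $\R\times\T^d$, let $w^{s,z}(t,x)=w(t-s,x-z)$.

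\begin{proposition}\label{p:main}
For every admissible $r$ there is a constant $L_0$ such that the following holds. For every interval $J\subset[0,1]$ and every $\e\in(0,1)$ there are a number $K$ and a divergence-free field $w$, vanishing for $t\notin[0,|J|/2]$, with these two properties.
\begin{enumerate}[(a)]
\item For all $(s,z)\in J^-\times\T^d$ we have $w^{s,z}\in X$ and $\|w^{s,z}\|_X\le\e$.
\item Let $(s,z)$ be uniformly distributed in $J^-\times\T^d$. Then for every divergence-free $u$ with $\|u\|<\infty$,
\[
\mathbb P\Big[u+w^{s,z}\notin\F\big(J,r,\e,K,L_0+2\|u\|_{L^1}\big)\Big]\le\e\,\|u\|^q .
\]
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Proposition \ref{p:main}]
We may assume $\e<1$. Consider the countably many pairs $(J,r)$ in which $J$ has rational endpoints and $r$ belongs to a fixed sequence of admissible exponents increasing to $r_*$. List them as $(J_m,r_m)_{m\ge1}$, so that each pair occurs infinitely often. Let $w_m$ and $K_m$ be given by Proposition \ref{p:main} for $r_m$, $J_m$ and $\e_m=2^{-m}\e$.

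Let $(s_m,z_m)$ be independent and uniformly distributed in $J_m^-\times\T^d$, and let $\mu$ be the law of
\[
w=\sum_{m\ge1}w_m^{s_m,z_m}.
\]
The series converges in $X$ uniformly in the parameters, and $\|w\|_X\le\e$. Thus $w$ is a continuous function on the compact space $\prod_m(J_m^-\times\T^d)$, and $\mu$ has compact support. It is clearly invariant under spatial translations.

Fix $u$. The field $u_m=u+w-w_m^{s_m,z_m}$ is independent of $(s_m,z_m)$, and $\|u_m\|_{L^1}\le\|u_m\|\le U:=\|u\|+C$. Condition on all the other parameters and apply Proposition \ref{p:main}(b) to $u_m$. This gives
\[
\mathbb P\big[u+w\notin\F(J_m,r_m,\e_m,K_m,L_0(r_m)+2U)\big]\le\e_mU^q .
\]
By the Borel--Cantelli lemma, almost surely only finitely many of these events occur. Each pair $(J,r)$ is listed infinitely often, the bound on the length depends only on $r$ and $u$, and $\e_m\to0$. By Lemma \ref{l:F}(c), $u+w$ is almost surely scrambling.
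\end{proof}

\section{The perturbation}\label{s:pert}

The rest of the paper proves Proposition \ref{p:main}. In this section we define $w$, estimate it, and describe the event on which it works. From now on $r$ is a fixed admissible exponent.

\subsection{Parameters}
Since $r'\bar\beta>d-1$, we can fix $\kappa$ with
\[
\frac{d-1}{\bar\beta}<\kappa<r' .
\]
In particular $\kappa>1$. Next we fix $\beta,\sigma>0$ such that, with $\nu:=(\beta-2\sigma)q-1$,
\begin{equation}\label{eq:exponents}
\kappa\alpha>d-1\qquad\text{for every }\alpha\in\{\beta,\nu,\bar\beta,d\}.
\end{equation}
In case (C) we take $\beta<\bar\beta$ close to $\bar\beta$, and $\sigma$ small. Then $\nu$ is close to $\bar\beta p^*-1=d-1$, so \eqref{eq:exponents} holds. In case (L) we take $\beta=d+1$ and $\sigma=1/2$, so that $\nu=d-1$.

Let $\Lambda$ be a power of $2$, and write $N=\Lambda^d=2^S$. We take $\Lambda$ so large that
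\begin{equation}\label{eq:Lambda1}
\Lambda^{1-\kappa}\le\frac1{100},\qquad\Lambda^{-\kappa\sigma}\le\frac12,
\end{equation}
and, for all $\alpha$ as in \eqref{eq:exponents},
\begin{equation}\label{eq:Lambda2}
C_0S\Lambda^{d-1-\kappa\alpha}\le\frac12,\qquad C_0S\Lambda^{-1}\le\frac12,\qquad C_0\Lambda^{-d(1-\kappa/r')}\le\frac12 .
\end{equation}
Here $C_0$ depends only on $d$, and is larger than the finitely many dimensional constants to which \eqref{eq:Lambda2} is applied below. Such a choice is possible because $S=d\log_2\Lambda$. Finally set
\[
A=4(d+3)NS .
\]
The letter $B$ denotes constants which may depend on all these parameters, but on nothing else.

\subsection{Definition of the mixers}
A \emph{mixer} $M$ is specified by a cube $Q$ of side $\ell\le1$, a \emph{gauge} $\delta\in(0,\ell]$, and a time interval $I$ of length $A\ell\delta^\beta$. It consists of finitely many shuttles and finitely many smaller mixers, its \emph{submixers}, which act one after another during $I$. Put
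\[
h=\ell/\Lambda,\qquad\delta_1=\delta\Lambda^{-\kappa}.
\]
By \eqref{eq:Lambda1}, $\delta_1\le h/100$. All submixers have gauge $\delta_1$, and all the shuttles of $M$ itself have size $\delta_1$.

\smallskip
\noindent\emph{Cells and rooms.} Divide $Q$ into $N$ \emph{cells} $Q_i=x_i+[0,h]^d$, labelled in any way by $i\in\{0,1\}^S$. Each cell contains four disjoint \emph{rooms} $R_{i,1},\dots,R_{i,4}$. The room $R_{i,k}$ is the cube of side $h/8$ centred at $x_i+h(\frac k5,\frac12,\dots,\frac12)$.

The centres of any two rooms can be joined by a path made of at most $d+3$ segments, each of length at most $\ell$, which stays at sup-distance at least $h/16$ from $\partial Q$ and from all other rooms. Indeed, measure coordinates from the corner of $Q$ and proceed as follows.
\begin{enumerate}[1.]
\item Move by $-he_2/4$, so that $x_2\equiv h/4 \pmod h$.
\item Move along $e_1$, inside the cell, until $x_1\equiv h/16\pmod h$.
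\item Move along $e_2$ until $x_2$ is $h/4$ less than that of the target.
\item Adjust the other $d-1$ coordinates, one at a time.
\item Move by $he_2/4$.
\end{enumerate}

\smallskip
\noindent\emph{Routes.} The \emph{route} from a room $R$ to another room $R'$ is the following sequence of operations.
\begin{enumerate}[1.]
\item Run submixers on the cubes concentric with $R$ of sides $h/8,h/16,\dots$, as long as the side exceeds $\delta_1$. Then run one on the concentric cube of side $\delta_1$.
\item Divide each segment of the path from $R$ to $R'$ into at most $h/\delta_1+1$ pieces of length at most $\Lambda\delta_1$. For each piece in turn, run a shuttle along it, and then a submixer on the cube of side $\delta_1$ centred at its end.
\item Run submixers on the cubes concentric with $R'$ of sides $h/8,h/16,\dots$ exceeding $\delta_1$, in increasing order. The last one is on $R'$.
\end{enumerate}
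Each operation starts when the previous one ends. Two consecutive concentric cubes have sides in ratio at most $2$. The sides of all the submixers of a route add up to at most $Ch$, and the lengths of its shuttles add up to at most $(d+3)\ell$. All the cubes of a route, and the supports of its shuttles, lie in $Q$ and avoid every room other than $R$ and $R'$.

\smallskip
\noindent\emph{Schedule.} For $0\le k\le S$, \emph{layer} $k$ consists of $N$ submixers $H_{i,k}$, one on each cell $Q_i$. We call them \emph{hubs}.

For $1\le k\le S$, \emph{round} $k$ consists of $2N$ routes. For each $i$ there is one from $R_{i,1}$ to $R_{i,3}$, and one from $R_{i,2}$ to $R_{j,4}$, where $j$ is $i$ with the $k$-th bit changed. Thus every room belongs to exactly one route of each round.

Starting at the beginning of $I$, we run
\[
\text{layer }0,\quad\text{round }1,\quad\text{layer }1,\quad\dots,\quad\text{round }S,\quad\text{layer }S .
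\]
Inside each layer or round, the hubs or routes are run one after another in a fixed order. Nothing happens in the remaining part of $I$.

We check that this fits into $I$. Write $\ell(M')$ for the side of a submixer $M'$. We have
\begin{equation}\label{eq:sides}
\sum_{M'}\ell(M')\le CNSh=CS\Lambda^{d-1}\ell .
\end{equation}
By \eqref{eq:Lambda2} it follows that
\begin{equation}\label{eq:contract}
\sum_{M'}\ell(M')\,\delta_1^\alpha\le\frac12\,\ell\delta^\alpha\qquad\text{for }\alpha\in\{\beta,\nu,\bar\beta,d\}.
\end{equation}
The case $\alpha=\beta$ shows that the submixers take at most half of $I$. The shuttles of $M$ have total length at most $2NS(d+3)\ell=A\ell/2$, so they also take at most half of $I$.

This completes the recursive definition. The \emph{descendants} of $M$ are $M$ itself, its submixers, their submixers, and so on. We define $w_M$ as the sum of the shuttles of all descendants of $M$.

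\subsection{Estimates on the perturbation}
All these shuttles act on time intervals with disjoint interiors. Hence $w_M$ is divergence free, vanishes outside $I\times Q$, and coincides with $w_{M'}$ on the time interval of any descendant $M'$. Iterating \eqref{eq:contract} gives
\begin{equation}\label{eq:tree}
\sum_{M'\text{ descendant of }M}\ell(M')\,\delta(M')^\alpha\le2\ell\delta^\alpha\qquad\text{for }\alpha\in\{\beta,\nu,\bar\beta,d\},
\end{equation}
where $\delta(M')$ is the gauge of $M'$.

\begin{lemma}\label{l:norm}
For every mixer,
\[
\int\|w_M(t)\|_{W^{1,p}}\,dt\le B\ell\delta^{\bar\beta},\qquad\iint|w_M|\,dx\,dt\le B\ell\delta^d .
\]
In case (C), moreover, $w_M\in C(\R;W^{1,p})$ and $\sup_t\|w_M(t)\|_{W^{1,p}}\le C\delta^{\bar\beta-\beta}$.
\end{lemma}

\begin{proof}
The shuttles of a descendant $M'$ have total length at most $A\ell(M')/2$ and size at most $\delta(M')$. The first two bounds therefore follow from Lemma \ref{l:shuttle} and \eqref{eq:tree}, with $\alpha=\bar\beta$ and $\alpha=d$.

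In case (C) we have $\beta<\bar\beta$. Each generation has finitely many shuttles, and those of the $n$-th generation have $W^{1,p}$ norm at most $C(\delta\Lambda^{-\kappa n})^{\bar\beta-\beta}$ at all times. Since their time supports are disjoint, the series converges uniformly in $W^{1,p}$ and satisfies the stated bound.
\end{proof}

\subsection{Links}
A \emph{link} of $M$ is a moving cube $K(t)=y(t)+[-\frac a2,\frac a2]^d$, defined for $t\in[s_0,s_1]$, of one of the following kinds.
\begin{enumerate}[(i)]
\item Between two consecutive submixers of a route. If they are concentric, then $s_0=s_1$ and $K$ is the smaller of the two cubes. Otherwise $K(t)$ is the cube of side $\delta_1$ carried by the shuttle between them.
\item From the end of $H_{i,k-1}$ to the start of a route of round $k$ leaving $Q_i$. Here $K$ is the first room of the route, at rest.
\item From the end of a route of round $k$ arriving in $Q_j$ to the start of $H_{j,k}$. Here $K$ is the last room of the route, at rest.
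\item From the start of $I$ to the start of $H_{i,0}$ (an \emph{entrance}), or from the end of $H_{i,S}$ to the end of $I$ (an \emph{exit}). Here $K=Q_i$, at rest.
\end{enumerate}
For every link,
\begin{equation}\label{eq:link}
w_M(t,x)=y'(t)\qquad\text{for }t\in(s_0,s_1)\text{ and $x$ in the interior of }K(t).
\end{equation}
In (i) this follows from Lemma \ref{l:shuttle}. In (ii)--(iv), the only operations during $(s_0,s_1)$ are hubs on other cells and, in (ii) and (iii), other routes of the same round. Their fields vanish in the interior of $K$.

We record three more properties, all immediate from the construction.
\begin{itemize}
\item Every link has $a\ge\delta_1$ and $s_1-s_0\le B\delta^\beta a$.
\item If a link follows or precedes a submixer, then $K(s_0)$, respectively $K(s_1)$, is contained in the cube of that submixer, and this cube has side at most $8a$.
\item By \eqref{eq:sides}, the number of links is at most $B\ell/\delta$.
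\end{itemize}

\begin{definition}
Let $u$ be a vector field. The mixer $M$ is \emph{calm} for $u$ if
\begin{equation}\label{eq:calm}
\int_{s_0}^{s_1}\fint_{K(t)}|u|\,dx\,dt\le\delta^{2\sigma}a
\end{equation}
holds for each of its links, and also for $K=Q$, $[s_0,s_1]=I$ and $a=\ell$. It is \emph{good} for $u$ if all its descendants are calm.
\end{definition}

\begin{lemma}\label{l:prob}
Let $M$ be a mixer on $Q=[0,1]^d$ with $I=[0,A\delta^\beta]$, and let $J\subset[0,1]$ be an interval with $|J|\ge2|I|$. Translate $M$ by $(s,z)$, uniformly distributed in $J^-\times\T^d$. Then the translated mixer is good for $u$ with probability at least
\[
1-B\delta^\nu|J|^{-1}\|u\|^q .
\]
\end{lemma}

\begin{proof}
For fixed $(t,x)\in I\times\T^d$, the point $(t+s,x+z)$ has a density bounded by $2/|J|$ on $J\times\T^d$. Consider one of the conditions \eqref{eq:calm}, with $s_0<s_1$, for a descendant of side $\ell'$ and gauge $\delta'$. Let $Z$ be the average of $|u|$ over the translated set $\{(t,x):s_0\le t\le s_1,\ x\in K(t)\}$. By Jensen's inequality and $q\le p^*$,
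\[
\mathbb E\,Z^q\le2|J|^{-1}\|u\|^q .
\]
Since $s_1-s_0\le B(\delta')^\beta a$, the condition can fail only if $Z\ge B^{-1}(\delta')^{2\sigma-\beta}$. This has probability at most $B(\delta')^{(\beta-2\sigma)q}|J|^{-1}\|u\|^q$.

The descendant has at most $B\ell'/\delta'$ conditions. It therefore fails to be calm with probability at most $B\ell'(\delta')^{\nu}|J|^{-1}\|u\|^q$. We conclude by summing over all descendants, using \eqref{eq:tree} with $\alpha=\nu$.
\end{proof}

\section{The random curves}\label{s:curves}

Fix $\delta_0\in(0,1]$ such that
\begin{equation}\label{eq:delta0}
(4d+2)\,\delta_0^\sigma\le\vartheta:=\frac{8^{-d}}6 .
\end{equation}
In this section $u\in L^1(0,1;W^{1,1})$ is divergence free, and $M_0$ is a mixer with time interval in $[0,1]$ and gauge at most $\delta_0$, which is good for $u$. We set $b=u+w_{M_0}$ and let $\Phi$ be the DiPerna--Lions flow of $b$. We will construct approximate generalized flows of $b$ whose endpoints are independent.

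\subsection{Motion along a link}

\begin{lemma}\label{l:stay}
Consider a link of a descendant of $M_0$ with gauge $\delta$. There is a set $E\subset K(s_0)$ with
\[
|E|\ge\big(1-(2d+1)\delta^\sigma\big)a^d
\]
such that, for $x\in E$, the trajectory $\Phi(t,s_0,x)$ stays in $K(t)$ during $[s_0,s_1]$ and has length at most $|y(s_1)-y(s_0)|+a$.
\end{lemma}

\begin{proof}
Write $\gamma_x(t)=\Phi(t,s_0,x)$ and
\[
f(x)=\int_{s_0}^{s_1}|u(t,\gamma_x(t))|\,\mathbf 1_{K(t)}(\gamma_x(t))\,dt .
\]
Since the flow preserves measure, \eqref{eq:calm} gives $\int f\le\delta^{2\sigma}a^{d+1}$.

Let $E$ be the set of $x\in K(s_0)$ such that $\gamma_x$ is a trajectory, $f(x)\le\delta^\sigma a$, and the distance from $x$ to $\partial K(s_0)$ exceeds $\delta^\sigma a$. The second condition removes measure at most $\delta^\sigma a^d$, and the third at most $2d\delta^\sigma a^d$.

As long as $\gamma_x(t)$ is in the interior of $K(t)$, \eqref{eq:link} gives $(\gamma_x-y)'=u(t,\gamma_x)$. For $x\in E$, the curve $\gamma_x-y$ thus travels a distance at most $\delta^\sigma a$ before $\gamma_x$ first meets the boundary. So it never meets the boundary. The bound on the length follows as well.
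\end{proof}

\subsection{Definition and estimates of the curves}

\begin{lemma}\label{l:curves}
There is a constant $B_1$, depending only on the parameters of Section \ref{s:pert}, such that the following holds. Let $M$ be a descendant of $M_0$, with cube $Q$, side $\ell$, gauge $\delta$ and time interval $I$, and let $n\ge0$. Then there are sets $G^\pm\subset Q$ with
\begin{equation}\label{eq:G}
|Q\setminus G^\pm|\le(4d+2)\,\delta^\sigma|Q|
\end{equation}
and a probability measure $\eta$ on absolutely continuous curves $I\to\T^d$ such that:
\begin{enumerate}[(a)]
\item the endpoint law is the uniform distribution on $G^-\times G^+$;
\item every time marginal has a density with $L^r$ norm at most $B_1\delta^{-d/r'}$;
\item almost every curve has length at most $B_1\ell$;
\item $\displaystyle\int\!\!\int_I|\gamma'-b(t,\gamma)|\,dt\,d\eta\le2^{-n}B_1\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
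We use induction on $n$, for all descendants at once.

\medskip
\noindent\emph{1. The case $n=0$.} Let $G^\pm=Q$. Join two independent uniform points of $Q$ by a segment, run at constant speed. Its length is at most $\sqrt d\,\ell$. At each time, one of the two points has weight at least $1/2$ in the convex combination, so the marginal density is at most $2^d\ell^{-d}\mathbf 1_Q$. Its $L^r$ norm is therefore at most $2^d\ell^{-d/r'}\le2^d\delta^{-d/r'}$.

By \eqref{eq:calm} for $K=Q$, Lemma \ref{l:norm} and $\delta\le\ell$, the left side of (d) is at most
\[
\sqrt d\,\ell+2^d\int_I\fint_Q\big(|u|+|w_M|\big)\le\sqrt d\,\ell+2^d\ell+2^dB\ell\,\frac{\delta^d}{\ell^d}\le B_1\ell,
\]
if $B_1$ is large enough.

\medskip
Now let $n\ge1$. For each submixer $M'$ of $M$, let $G^\pm(M')$ and $\eta_{M'}$ be given by the case $n-1$.

\medskip
\noindent\emph{2. Gates.} For each link of $M$, let $E$ be the set from Lemma \ref{l:stay} and let $T=\Phi(s_1,s_0,\cdot)$. If the link leads from the submixer $M'$ to the submixer $M''$, its \emph{gate} is
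\[
\Gamma=E\cap G^+(M')\cap T^{-1}\big(G^-(M'')\big).
\]
For an entrance we omit the second set, and for an exit we omit the third.

The set $E$ lies in the cube of $M'$, and $T(E)$ lies in the cube of $M''$. These cubes have volume at most $8^da^d$. Since $T$ preserves measure, \eqref{eq:delta0} and \eqref{eq:G} give
\begin{equation}\label{eq:gate}
|\Gamma|\ge\big(1-\vartheta-2\cdot8^d\vartheta\big)a^d\ge\frac12a^d .
\end{equation}

Let $G_i^-$ be the gate of the entrance in $Q_i$. Let $G_j^+$ be the image under $T$ of the gate of the exit in $Q_j$. These are subsets of $Q_i$ and $Q_j$. By \eqref{eq:Lambda1}, each of them misses a fraction at most
\[
(2d+1)\delta^\sigma+(4d+2)\delta_1^\sigma\le(4d+2)\delta^\sigma
\]
of its cell. Hence the sets $G^\pm=\bigcup_iG_i^\pm$ satisfy \eqref{eq:G}.

\medskip
\noindent\emph{3. The random curve.} Choose $i$ and $j$ independently, with probabilities $|G_i^-|/|G^-|$ and $|G_j^+|/|G^+|$. Each of these probabilities is at most $2/N$. For $0\le k\le S$ put
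\[
i(k)=(j_1,\dots,j_k,i_{k+1},\dots,i_S).
\]
The labels $i(k-1)$ and $i(k)$ differ at most in the $k$-th bit. So exactly one route of round $k$ leads from $Q_{i(k-1)}$ to $Q_{i(k)}$.

The \emph{itinerary} of $(i,j)$ consists of the hubs $H_{i(k),k}$, the submixers of these $S$ routes, the links between consecutive ones, the entrance in $Q_i$ and the exit in $Q_j$. It is an alternating sequence of links and submixers whose time intervals tile $I$.

Given $(i,j)$, choose a uniformly distributed point in the gate of each link of the itinerary, all independently. During each link, let the curve be the trajectory of $\Phi$ starting from the chosen point. For each submixer $M'$ of the itinerary, this determines an entry point in $G^-(M')$ and an exit point in $G^+(M')$. During $M'$, draw the curve from $\eta_{M'}$ conditioned on these two endpoints. Let $\eta$ be the law of the resulting curve. Property (a) holds by construction.

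\medskip
\noindent\emph{4. The load of a submixer.} Fix a submixer $M'$. A given hub in layer $k$ lies on the itineraries of exactly $2^k\cdot2^{S-k}=N$ pairs $(i,j)$. An itinerary which contains a route also contains the hub before that route. Hence $M'$ is used with probability at most $N\cdot(2/N)^2=4/N$.

Condition on a pair $(i,j)$ which uses $M'$. The entry and exit points are independent. By \eqref{eq:gate}, each is uniformly distributed on a set which fills a fraction at least $8^{-d}/2$ of the cube of $M'$. Their joint law is therefore at most $4\cdot64^d$ times the uniform distribution on $G^-(M')\times G^+(M')$, which is the endpoint law of $\eta_{M'}$. In particular, the conditioning in Step 3 is well defined.

Let $\widehat\eta_{M'}$ be the law of the piece of the curve during $M'$, restricted to the event that $M'$ is used. We have shown that
\begin{equation}\label{eq:load}
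\widehat\eta_{M'}\le\frac{C_2}N\,\eta_{M'},\qquad C_2=16\cdot64^d .
\end{equation}

\medskip
\noindent\emph{5. Proof of (b).} Fix $t\in I$. At most one submixer contains $t$ in the interior of its time interval. By \eqref{eq:load}, the curves which use it contribute a density with $L^r$ norm at most $C_2N^{-1}B_1\delta_1^{-d/r'}$.

All other curves are on a link at time $t$. Given $(i,j)$, the point $\gamma(t)$ is then uniformly distributed on the image of a gate under the flow. By \eqref{eq:gate}, this image has measure at least $\delta_1^d/2$. By convexity, these curves contribute a density with $L^r$ norm at most $2\delta_1^{-d/r'}$. Altogether,
\[
\|\rho_t\|_{L^r}\le\Big(2\Lambda^{\kappa d/r'}+C_2\Lambda^{-d(1-\kappa/r')}B_1\Big)\delta^{-d/r'}\le B_1\delta^{-d/r'},
\]
by \eqref{eq:Lambda2}, provided $B_1\ge4\Lambda^d$.

\medskip
\noindent\emph{6. Proof of (c).} The sides of the submixers on an itinerary add up to at most $CSh$, and so do the sides of its links. Its shuttles have total length at most $(d+3)S\ell$. By the inductive hypothesis and Lemma \ref{l:stay}, the length of the curve is at most
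\[
CS\Lambda^{-1}B_1\ell+CS\ell\le B_1\ell,
\]
by \eqref{eq:Lambda2}, provided $B_1\ge2CS$.

\medskip
\noindent\emph{7. Proof of (d).} On the links the curve is a trajectory of $b$. By \eqref{eq:load}, the inductive hypothesis and \eqref{eq:sides}, the left side of (d) is at most
\[
\frac{C_2}N\sum_{M'}2^{1-n}B_1\,\ell(M')\le CS\Lambda^{-1}\,2^{1-n}B_1\ell\le2^{-n}B_1\ell,
\]
again by \eqref{eq:Lambda2}.
\end{proof}

\section{Proof of Proposition \ref{p:main}}

Let $J$ and $\e$ be given. Let $M$ be the mixer on $Q=[0,1]^d$ with gauge $\delta\le\delta_0$ and time interval $I=[0,A\delta^\beta]$, and set $w=w_M$. We choose $\delta$ so small that the following hold.
\begin{itemize}
\item $A\delta^\beta\le|J|/2$.
\item $\|w^{s,z}\|_X\le\e$ and $\|w\|_{L^1}\le1$, which is possible by Lemma \ref{l:norm}.
\item $B\delta^\nu|J|^{-1}\le\e$, where $B$ is the constant in Lemma \ref{l:prob}.
\item $\big(1-(4d+2)\delta^\sigma\big)^{-2}\le1+\e$.
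\end{itemize}
Then (a) holds. Put
\[
K=\max\{2,B_1\delta^{-d/r'}\},\qquad L_0=B_1+2 .
\]
The constant $L_0$ does not depend on $J$ or $\e$, as required.

\medskip
\noindent\emph{1. Backgrounds which are smooth in space.} Suppose first that $u\in L^1(0,1;W^{1,1})$, and that the translate of $M$ by $(s,z)$ is good for $u$. Let $b=u+w^{s,z}$, and apply Lemma \ref{l:curves} to this translate for every $n$. We obtain probability measures $\eta_n$ on curves defined on $s+I\subset J$. Their endpoint laws are at most $(1+\e)\Leb^d\otimes\Leb^d$, their marginals have $L^r$ norm at most $K$, and their curves have length at most $B_1$. Moreover,
\[
\int\!\!\int_{s+I}|\gamma'-b(t,\gamma)|\,dt\,d\eta_n\le2^{-n}B_1\to0 .
\]
By Lemma \ref{l:compact}, $b\in\F(s+I,r,\e,K,B_1)$. Lemma \ref{l:F}(c) then gives
\begin{equation}\label{eq:final}
u+w^{s,z}\in\F\big(J,r,\e,K,L_0+2\|u\|_{L^1}\big).
\end{equation}
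By Lemma \ref{l:prob}, this happens with probability at least $1-\e\|u\|^q$.

\medskip
\noindent\emph{2. General backgrounds.} Now let $u$ be any divergence-free field with $\|u\|<\infty$, and let $u_j$ be spatial mollifications of $u$. Then $u_j\to u$ in $Y$, $\|u_j\|\le\|u\|$ and $\|u_j\|_{L^1}\le\|u\|_{L^1}$.

By Step 1, for each $j$ the field $u_j+w^{s,z}$ belongs to the set on the right of \eqref{eq:final} with probability at least $1-\e\|u\|^q$. By Fatou's lemma, with at least the same probability this happens for infinitely many $j$. The set is closed in $Y$ by Lemma \ref{l:F}(a), so on this event it also contains $u+w^{s,z}$.

This proves (b). Proposition \ref{p:main} is established, and with it Theorems \ref{thm:main} and \ref{thm:ae}. \qed

\end{document}
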